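# A universal optimal algorithm for maximizing $k$-submodular functions and their relatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Submodularity has been generalized to functions of variables over a finite domain in many ways. Examples are $k$-submodular functions, skew bisubmodular functions, and submodular functions on products of lattices. Approximation algorithms for maximizing them have been designed one class at a time, and the best ratio is known only in a few cases.

We characterize the best ratio in the value oracle model for every class that is defined by strictly feasible linear inequalities on one or two variables and has diminishing returns. The best ratio equals a first-order version of the symmetry gap. One randomized polynomial-time algorithm, which is not told the class, attains this ratio up to $o(1)$ for all classes. Any better ratio requires exponentially many queries. For $k$-submodular functions and for lattices, a constant number of adaptive rounds suffices to come within $\varepsilon$ of the best ratio.

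**Key words.** $k$-submodular function, lattice, symmetry gap, randomized algorithm, approximation

**AMS subject classifications.** 90C27, 68W25

## 1. Introduction

A nonnegative submodular set function can be maximized within a factor $1/2$ [2], and a better factor needs exponentially many value oracle queries [7]. Many generalizations of this problem give each element a label from a finite set $D$. The input is then a function $f:D^V\to\mathbb R_+$, accessed by value queries, and we write $n=|V|$. A randomized algorithm is a $c$-approximation if its output has expected value at least $c\max f$.

The most studied case is $k$-submodularity [10], where $D=\{0,1,\dots,k\}$. After the work of Ward and Živný [19], Iwata, Tanigawa and Yoshida [13] obtained the ratio $1/2$, and $k/(2k-1)$ for monotone functions. Oshima [15] improved $1/2$ to $(k^2+1)/(2k^2+1)$ for $k\ge3$, and to $(\sqrt{17}-3)/2$ for $k=3$. That paper ends by asking for a systematic way to obtain better ratios. Recently Chen [5] showed that $k/(2k-1)$ cannot be exceeded, and Aggarwal [1] attained it, up to $\varepsilon$, for nonmonotone functions with $k\ge5$.

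Other classes have their own algorithms. The ratio $1/(1+r)$ is known for orthant submodular, $r$-wise monotone functions [19]. The ratio $8/25$ is known for all skew bisubmodular functions [12], and $1/2$ for products of chains [14]. On the negative side, Vondrák's symmetry gap [18] is a general source of hard instances, but it does not provide matching algorithms.

In this paper we give a matching algorithm for all classes of the following kind. We write $x^{u\leftarrow d}$ for $x$ with its $u$-th entry replaced by $d$.

**Definition 1.1.** Let $D$ be a finite partially ordered set with least element $0$. Let $\mathcal A\subset\mathbb R^D$ be a finite set of vectors whose entries sum to zero. Let $\mathcal B\subset\mathbb R^{D\times D}$ be a finite set of matrices whose rows and columns sum to zero. The class $\mathcal C=\mathcal C(\mathcal A,\mathcal B)$ consists of all $f:D^V\to\mathbb R_+$, for all finite $V$, such that
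$$\sum_d\alpha(d)f(x^{u\leftarrow d})\ge0,\qquad \sum_{d,d'}\beta(d,d')f(x^{u\leftarrow d,\,v\leftarrow d'})\ge0$$
for all $x\in D^V$, $u\ne v$, $\alpha\in\mathcal A$ and $\beta\in\mathcal B$. The class is *regular* if the following hold.

1. *Diminishing returns.* For all $a<a'$ and $b<b'$ in $D$, the set $\mathcal B$ contains the inequality $f(a',b)-f(a,b)\ge f(a',b')-f(a,b')$.
2. *Strict feasibility.* There are a vector $p$ and a symmetric matrix $q$ with $\langle\alpha,p\rangle>0$ for all $\alpha\in\mathcal A$ and $\langle\beta,q\rangle>0$ for all $\beta\in\mathcal B$.

All the classes mentioned above are regular (Section 2.1).

Let $\Delta$ be the set of probability distributions on $D$. We identify a label with its point mass. The multilinear extension $F:\Delta^V\to\mathbb R_+$ is the expected value of $f$ when the labels are drawn independently. Put $\partial_{u,d}F(y)=F(y^{u\leftarrow d})-F(y^{u\leftarrow0})$.

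**Definition 1.2.** Given a partition of $V$ into blocks, call $y\in\Delta^V$ *symmetric* if it is constant on each block. The partition is *equitable* for $f$ if $\partial_{u,d}F(y)=\partial_{v,d}F(y)$ whenever $y$ is symmetric, $d\in D$, and $u,v$ lie in the same block. The *first-order symmetry gap* of $\mathcal C$ is
$$\gamma(\mathcal C)=\inf\ \frac{\max\{F(y):y\text{ is symmetric}\}}{\max f},$$
where the infimum is over all nonzero $f\in\mathcal C$ and all equitable partitions for $f$.

The orbits of a permutation group that preserves $f$ form an equitable partition. So this notion includes the symmetry gaps of [18] for unconstrained problems.

**Theorem 1.3.** Let $\mathcal C$ be a regular class, let $\gamma=\gamma(\mathcal C)$, and fix $\varepsilon>0$.

- **(a)** Every randomized $(\gamma+\varepsilon)$-approximation algorithm for $\mathcal C$ needs $2^{\Omega(n)}$ queries.
- **(b)** There is a randomized $(\gamma-\varepsilon)$-approximation algorithm for $\mathcal C$ that uses $O(n^4)$ queries and arithmetic operations.
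- **(c)** If $D$ has a greatest element, or if $\mathcal C$ is a class of $k$-submodular functions with $k\ge2$, then $O(n^3)$ queries in $O(1)$ adaptive rounds suffice in (b).

Moreover, for each set $D$ there is one randomized polynomial-time algorithm whose ratio is $\gamma(\mathcal C)-o(1)$, as $n\to\infty$, on every regular class $\mathcal C$ over $D$.

Thus the best ratio for any of these classes is a question about finite instances, with no reference to algorithms. Any lower bound on $\gamma$ gives an algorithm. As examples, we prove $\gamma>0.156$ for every regular class, and $\gamma\ge1/e$ for submodular functions on powers of any finite lattice. The first bound exceeds $1/(1+r)$ for $r\ge6$. Part (c) extends the constant adaptivity known for set functions [4].

Theorem 1.3 is a value oracle analogue of Raghavendra's theorem for constraint satisfaction [16]. The closest earlier work that we know is [21]. It determines the threshold for DR-submodular maximization over down-closed convex sets, and it uses linear programming duality to obtain a first-order identity that hides a partition. That result concerns one class under constraints. Ours concerns all regular classes without constraints. Part (a) adapts the argument of [7, 18], and our main contribution is the converse. It treats the iterate of online gradient ascent [20] as a forecast of the optimal solution, an idea borrowed from calibration [9].

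Section 2 gives examples and basic lemmas. Section 3 proves the hardness result. Section 4 presents the algorithm and the explicit bounds, and Section 5 concludes.

## 2. Preliminaries and previous work

### 2.1. Examples of regular classes

In each example, $\mathcal B$ consists only of the diminishing returns inequalities. Let $\mathrm{ht}(d)$ be the length of a longest chain from $0$ to $d$. Then $q(d,d')=-\mathrm{ht}(d)\,\mathrm{ht}(d')$ satisfies these inequalities strictly, so only $p$ has to be found.

First let $D=\{0,\dots,k\}$, with $0$ below the pairwise incomparable labels $1,\dots,k$. Diminishing returns is then orthant submodularity. Write $m_i=f(x^{u\leftarrow i})-f(x^{u\leftarrow0})$. We obtain the following classes.

- The $k$-submodular functions are given by $m_i+m_j\ge0$ for $i\ne j$ [19].
- The monotone $k$-submodular functions are given by $m_i\ge0$.
- The $r$-wise monotone functions are given by $\sum_{i\in I}m_i\ge0$ for $|I|=r$ [19].
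- The skew bisubmodular functions are given by $k=2$ and $cm_1+m_2\ge0$, for a fixed $c\in(0,1]$ [11].

In all four cases $p=\mathrm{ht}$ works.

Next let $D$ be a finite lattice. A function on $D^V$ is submodular if and only if it has diminishing returns and is submodular in each variable separately [17, Section 2.6]. The latter means $f(a)+f(b)\ge f(a\wedge b)+f(a\vee b)$ for incomparable $a,b$. Here $p=-3^{\mathrm{ht}}$ works.

### 2.2. Admissible functions

From now on, a regular class $\mathcal C$ is fixed. For a finite set $J$, we use the numbers $y_j(d)$ with $d\neq0$ as coordinates on $\Delta^J$. We write $\partial_{j,d}$ for the partial derivatives, with $\partial_{j,0}=0$. This agrees with the notation for $F$. A point is *$\delta$-interior* if $y_j(d)\ge\delta$ for all $j\in J$ and all $d\in D$.

A $C^2$ function $H$ on $\Delta^J$ is *admissible* if
$$H\ge0,\qquad\sum_d\alpha(d)\,\partial_{j,d}H\ge0,\qquad\sum_{d,d'}\beta(d,d')\,\partial_{j,d}\partial_{j',d'}H\ge0\tag{2.1}$$
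everywhere, for all $\alpha\in\mathcal A$, $\beta\in\mathcal B$ and $j,j'\in J$. The case $j=j'$ is included. It is *strictly admissible* if all these inequalities are strict.

The multilinear extension of any $f\in\mathcal C$ is admissible. Indeed, (2.1) is an average of the defining inequalities, except for the second derivatives with $j=j'$, which vanish. Admissibility is preserved by nonnegative combinations. By the chain rule, it is also preserved when each $y_j$ is replaced by a convex combination of new variables and fixed distributions.

For large $K_1$ and larger $K_0$, the polynomial
$$R_0(y)=K_0+K_1\langle p,y\rangle+y^{\top}qy$$
is strictly admissible on $\Delta$. Hence $R(y)=R_0(\sum_jw_jy_j)$ is strictly admissible on $\Delta^J$ for any positive weights $w_j$ with sum one. By compactness, adding a suitable multiple of $R$ repairs any error in (2.1) that is uniformly small.

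The next lemma collects standard consequences of diminishing returns (compare [3, 7]).

**Lemma 2.1.** Let $H$ be admissible and $H\le1$.

1. Each $\partial_{j,d}H$ is nonincreasing in every coordinate, and $H$ is concave along nonnegative directions.
2. If $y$ is $\delta$-interior, then $\sum_j|\partial_{j,d}H(y)|\le2/\delta$ for each $d$.
3. Let $\eta\in(0,1)$, and let $\pi\in\Delta^J$ satisfy $\pi_j(0)\ge1-\eta$ for all $j$. Then $H((1-\eta)y+\eta\pi)\ge(1-\eta)^2H(y)$ for all $y$.

*Proof.* Diminishing returns with $a=b=0$ says that all second partial derivatives are nonpositive. This gives 1.

For 2, let $S$ be the set of $j$ with $\partial_{j,d}H(y)>0$. Add $t\in[-\delta,\delta]$ to each coordinate $y_j(d)$ with $j\in S$. This gives a concave function of $t$ with values in $[0,1]$, so its derivative at $0$ has absolute value at most $1/\delta$. The same applies to the set of $j$ with negative derivative.

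For 3, put $y'=(1-\eta)y+\eta\boldsymbol0$, where $\boldsymbol0$ gives every index the label $0$. Concavity and nonnegativity give $H(y')\ge(1-\eta)H(y)$. Write $\pi=(1-\eta)\boldsymbol0+\eta\pi'$ with $\pi'\in\Delta^J$. The point $(1-\eta)y+\eta\pi$ lies at parameter $\eta$ on the segment from $y'$ to $(1-\eta)y+\eta\pi'$. The direction of this segment is nonnegative, so we lose at most another factor $1-\eta$. ∎

Suppose that a ground set is split into groups indexed by $J$. The *profile* $y(x)\in\Delta^J$ of an assignment $x$ lists the empirical distributions of its labels on the groups.

**Lemma 2.2.** Let $H$ be strictly admissible and let $H_N\to H$ in $C^2(\Delta^J)$. Let group $j$ have $w_jN$ elements, where $w_j>0$ is fixed. Then $x\mapsto H_N(y(x))$ belongs to $\mathcal C$ for all large $N$.

*Proof.* The function is positive for large $N$. Changing one label in group $j$ from $0$ to $d$ changes its value by $(\partial_{j,d}H+o(1))/(w_jN)$. The mixed difference for two distinct elements of groups $j$ and $j'$ is $(\partial_{j,d}\partial_{j',d'}H+o(1))/(w_jw_{j'}N^2)$. Both estimates are uniform in $x$. By the zero-sum conditions, the inequalities of Definition 1.1 are combinations of these differences. So they follow from the strict form of (2.1). ∎

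## 3. Hardness for every regular class

We follow Vondrák [18] and flatten the function near the symmetric points. Equitability supplies the one consequence of symmetry that this needs.

*Proof of Theorem 1.3(a).* Take $f\in\mathcal C$ with $\max f=f(o)=1$, and an equitable partition whose symmetric points have value at most $\gamma+\varepsilon/4$. Let $\bar y$ be obtained from $y\in\Delta^V$ by averaging over each block. Put
$$\bar F(y)=F(\bar y),\qquad E=\bar F-F,\qquad\rho=\|y-\bar y\|_2.$$
Both $F$ and $\bar F$ are admissible. By equitability, $E$ and $\nabla E$ vanish at all symmetric points. Hence $|E|=O(\rho^2)$ and $\|\nabla E\|=O(\rho)$, with constants depending on $f$.

Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For a small $\kappa>0$, put $\chi=\chi_0(\kappa\ln(1/\rho))$, with $\chi=1$ at $\rho=0$. Then $\chi$ is smooth, and
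$$\|\nabla\chi\|=O(\kappa/\rho),\qquad\|\nabla^2\chi\|=O(\kappa/\rho^2).$$
Consider $F+\chi E=(1-\chi)F+\chi\bar F$. At each point, its first and second derivatives differ by $O(\kappa)$ from the same convex combination of those of $F$ and $\bar F$.

Let $R$ have equal weights, and choose $\theta>0$ with $\theta\max R\le\varepsilon/4$. For small $\kappa$, the function
$$H=F+\chi E+\theta R$$
is strictly admissible. We also take $\kappa$ so small that $\chi(o)E(o)=0$. Then $H(o)\ge1$.

Replace each $u\in V$ by a group of $N$ elements. By Lemma 2.2, $H(y(x))$ belongs to $\mathcal C$ for large $N$, and its maximum is at least $1$. Now permute the new elements uniformly at random within each enlarged block.

For a fixed assignment $x$, Hoeffding's inequality for sampling without replacement gives $\rho\le e^{-2/\kappa}$ with probability $1-e^{-\Omega(N)}$. On this event the value of $x$ is $(\bar F+\theta R)(y(x))$. This number does not depend on the permutation, and it is at most $\gamma+\varepsilon/2$.

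Fix the random bits of an algorithm that makes $Q$ queries, and run it on $(\bar F+\theta R)(y(\cdot))$. With probability $1-(Q+1)e^{-\Omega(N)}$, all its queries and its output satisfy the event above. In that case it behaves in the same way on the permuted instance. Since $H\le1+\varepsilon/4$, its expected value there is at most $\gamma+\varepsilon/2+O(Qe^{-\Omega(N)})$. So the ratio $\gamma+\varepsilon$ requires $Q=2^{\Omega(N)}$. ∎

## 4. A randomized algorithm for every regular class

### 4.1. Key lemma

The algorithm keeps a vector $x\in\Delta^V$, where $x_u$ is a forecast of the optimal label of $u$. It sorts the elements into finitely many types according to their forecasts. It samples only from distributions that treat elements of the same type alike.

A *plan* is a finite object with the following parts:

- a finite set $T$ of types;
- a map $\tau:\Delta\to T$ that depends only on $(\lfloor Mx(d)\rfloor)_{d\in D}$ for some integer $M$;
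- a finite set $Z$ of rational points in the interior of $\Delta^T$;
- rational numbers $\lambda(z,\xi,a,d)$ for $z\in Z$, $\xi\in T$ and $a,d\in D$.

Given $x\in\Delta^V$, a plan defines points $y^z\in\Delta^V$ and vectors $g_u\in\mathbb R^D$ by
$$y^z_u=z_{\tau(x_u)},\qquad g_u(a)=\sum_{z\in Z}\sum_{d\in D}\lambda(z,\tau(x_u),a,d)\,\partial_{u,d}F(y^z).\tag{4.1}$$

**Lemma 4.1.** For every $\eta\in(0,1/2)$ there is a plan with the following property. For every $V$, every $f\in\mathcal C$ on $V$ with $\max f=1$, every $o\in D^V$ and every $x\in\Delta^V$,
$$\max_{z\in Z}F(y^z)+\sum_{u\in V}\langle g_u,\,o_u-x_u\rangle\ \ge\ \gamma f(o)-6\eta.\tag{4.2}$$

So either some $y^z$ is good, or the directions $g_u$ move the forecast toward the optimum. The plan does not depend on $n$ or $f$. We prove the lemma in Section 4.3, after deriving the theorem from it.

### 4.2. The algorithm

**Algorithm 1.** The input is $f$, a plan, and a number $m$ of rounds.

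1. Let $x^1_u$ be the uniform distribution on $D$, for each $u\in V$.
2. For $t=1,\dots,m$, do the following.
   - Form the points $y^z$ from $x^t$. Draw $n^2$ independent assignments from each $y^z$.
   - For every drawn $s$, query $s$ and all $s^{u\leftarrow d}$.
   - Estimate $\partial_{u,d}F(y^z)$ by the sample mean of $f(s^{u\leftarrow d})-f(s^{u\leftarrow0})$. Substitute the estimates in (4.1) to obtain $\hat g^t_u$.
   - Put $\sigma_u^t=(\sum_{i\le t}\|\hat g^i_u\|^2)^{1/2}$. Let $x_u^{t+1}$ be the Euclidean projection of $x_u^t+\hat g_u^t/\sigma_u^t$ onto $\Delta$. If $\sigma^t_u=0$, leave $x_u$ unchanged.
3. Return the best assignment queried.

The update is online gradient ascent [20] with adaptive step sizes [6]. Each round makes $O(n^3)$ queries, which can be asked in parallel.

*Proof of the rest of Theorem 1.3.* The algorithm is invariant under scaling, so let $\max f=f(o)=1$. Use the plan of Lemma 4.1 with $\eta\le\varepsilon/7$. Constants below depend only on the plan.

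Projection does not increase the distance to $o_u$. So, whenever $\sigma_u^t>0$,
$$\langle\hat g_u^t,o_u-x_u^t\rangle\le\frac{\sigma_u^t}2\left(\|x_u^t-o_u\|^2-\|x_u^{t+1}-o_u\|^2\right)+\frac{\|\hat g_u^t\|^2}{2\sigma_u^t}.$$
The squared diameter of $\Delta$ is $2$, and $\sigma_u^t$ is nondecreasing. Thus each of the two terms on the right sums over $t$ to at most $\sigma_u^m$.

Let $g^t_u$ be the exact vector (4.1) at $x^t$. Given the past, $\hat g_u^t$ has mean $g_u^t$ and variance $O(1/n^2)$. Hence
$$\mathbb E\sum_{t,u}\langle g_u^t,o_u-x_u^t\rangle\le2\sum_u\Big(\mathbb E\sum_t\|g_u^t\|^2\Big)^{1/2}+O(\sqrt m).\tag{4.3}$$

All the points $y^z$ are $\delta$-interior for some $\delta>0$ that depends only on the plan. Lemma 2.1 gives $\sum_u\|g_u^t\|=O(1)$. By the Cauchy–Schwarz inequality, (4.3) is $O(\sqrt{nm})$.

Given the past, the best sample of round $t$ has expected value at least $\max_zF(y^z)$. Averaging (4.2) over the rounds, we find that the output has expected value at least
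$$\gamma-6\eta-O(\sqrt{n/m}).\tag{4.4}$$
A suitable $m=O(n)$ proves (b).

For (c), we find numbers $b_u$ with $\sum_ub_u=O(1)$ such that $|\partial_{u,d}F(y)|\le b_u$ at all $\delta$-interior points $y$. Let $y^-$ put mass $\delta$ on each nonzero label and the rest on $0$. Then $\partial_{u,d}F(y)\le\partial_{u,d}F(y^-)$. A lower bound is obtained as follows.

- If $D$ has a greatest element, let $y^+$ put mass $\delta$ on each other label and the rest on that element. Diminishing returns gives $\partial_{u,d}F(y)\ge\partial_{u,d}F(y^+)$.
- If $f$ is $k$-submodular and $d\ne0$, take another nonzero label $d'$. Then $\partial_{u,d}F(y)\ge-\partial_{u,d'}F(y)\ge-\partial_{u,d'}F(y^-)$.

The points $y^\pm$ are $\delta$-interior, so Lemma 2.1 gives the required $b_u$. Now (4.3) is $O(\sqrt m)$, and a constant $m$ suffices.

Finally, consider the following algorithm. For every choice of the label $0$, and every plan whose description has at most $\log_2n$ bits, it runs Algorithm 1 with $m=n^2$. It returns the best result. This takes polynomial time. For each regular class and each $\eta$, the plan of Lemma 4.1 is among those tried once $n$ is large. By (4.4), the ratio is $\gamma-o(1)$. ∎

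### 4.3. Proof of Lemma 4.1

Let $U$ be the set of $\pi$ in the interior of $\Delta$ with $\pi(0)>1-\eta$. It is nonempty and open. For large $M$ we can therefore choose a finite set $T$ of rational interior points of $\Delta$, and a map $\tau$ of the required form, such that
$$\tau(x)\in(1-\eta)x+\eta U\qquad\text{for all }x\in\Delta.\tag{4.5}$$
Thus each type $\xi\in T$ is itself a distribution on $D$.

We work on $\Delta^{T\times D}$. The index $(\xi,a)$ stands for the elements of type $\xi$ whose hidden label is $a$. We regard $z\in\Delta^T$ as the point with $y_{\xi,a}=z_\xi$ for all $a$. The *planted point* $y^*$ is given by $y^*_{\xi,a}=a$.

Let $\mathcal H$ be the convex set of admissible polynomials $H\le1$ on $\Delta^{T\times D}$. Define the *defect* of a polynomial $H$ at $z\in\Delta^T$ by
$$(\mathfrak dH)_{\xi,a,d}(z)=\partial_{(\xi,a),d}H(z)-\xi(a)\sum_{b\in D}\partial_{(\xi,b),d}H(z).$$
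Note that $\sum_a(\mathfrak dH)_{\xi,a,d}=0$.

We show in three steps that a small defect forces a good point $z$, and then apply duality.

#### 4.3.1. Zero defect

**Claim 4.2.** If $H$ is a strictly admissible polynomial with $\mathfrak dH=0$ on $\Delta^T$, then $\max_{z\in\Delta^T}H(z)\ge\gamma H(y^*)$.

*Proof.* Take a group of $\xi(a)N$ elements for each $(\xi,a)$, where $N$ is a large multiple of all denominators. For a polynomial $P$, put $(B_NP)(y)=\mathbb E\,P(y(x))$, where the labels in group $(\xi,a)$ are drawn independently from $y_{\xi,a}$.

The Bernstein operator $B_N$ maps the finite-dimensional space of polynomials of degree at most $\deg H$ to itself. On this space it tends to the identity. So $H_N=B_N^{-1}H$ exists for large $N$ and tends to $H$. By Lemma 2.2, $f(x)=H_N(y(x))$ belongs to $\mathcal C$ for large $N$.

The extension $F$ equals $H$ at every point that is constant on the groups. In particular, $\max f\ge H(y^*)$. Form one block for each $\xi$ by merging the groups $(\xi,a)$. The symmetric points are then the points $z\in\Delta^T$.

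The function $f$ is invariant under permutations within each group. So, for $u$ in group $(\xi,a)$,
$$\partial_{u,d}F(z)=\frac{\partial_{(\xi,a),d}H(z)}{\xi(a)N}=\frac1N\sum_b\partial_{(\xi,b),d}H(z).$$
The last expression does not depend on $a$. Hence the partition is equitable, and the claim follows from the definition of $\gamma$. ∎

#### 4.3.2. Small defect

Fix a smooth probability density $\omega$ with compact support in $U^T$. Put
$$\Omega=\{(1-\eta)z+\eta\pi:\ z\in\Delta^T,\ \pi\in\operatorname{supp}\omega\}.$$
This set is compact, and its points are $\delta$-interior for some $\delta>0$. From here on, constants may depend on $\mathcal C$, $\eta$, $T$ and $\omega$, but not on $H$.

**Claim 4.3.** There is a constant $L_0$ such that every $H\in\mathcal H$ satisfies
$$\gamma H(y^*)\le\max_{z\in\Omega}H(z)+L_0\int_\Omega\|\mathfrak dH(z)\|_\infty\,dz+2\eta.$$

*Proof.* We first smooth $H$ along $\Delta^T$. Put
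$$\tilde H(y)=\int H\big((1-\eta)y+\eta\pi\big)\,\omega(\pi)\,d\pi.$$
This is an admissible polynomial. It satisfies $\tilde H(z)\le\max_\Omega H$ for $z\in\Delta^T$. By Lemma 2.1, it also satisfies $\tilde H(y^*)\ge H(y^*)-2\eta$. Its defect is
$$\mathfr{}\mathfrak d\tilde H(z)=(1-\eta)\int\mathfrak dH\big((1-\eta)z+\eta\pi\big)\,\omega(\pi)\,d\pi.$$
After the substitution $z'=(1-\eta)z+\eta\pi$, derivatives in $z$ fall on $\omega$. So, for any $\theta>\int_\Omega\|\mathfrak dH\|_\infty$, the $C^2$ norm of $\mathfrak d\tilde H$ on $\Delta^T$ is $O(\theta)$.

We next cancel the defect. Put $\bar y_\xi=\sum_a\xi(a)y_{\xi,a}$, and define
$$E(y)=\sum_{\xi,a,d}(\mathfrak d\tilde H)_{\xi,a,d}(\bar y)\;y_{\xi,a}(d).$$
Then $\|E\|_{C^2}=O(\theta)$.

Differentiate $E$ at a point $z\in\Delta^T$. The terms that come from $\bar y$ cancel, because the defect sums to zero over $a$. Hence $\partial_{(\xi,a),d}E(z)=(\mathfrak d\tilde H)_{\xi,a,d}(z)$. This gives $\mathfrak dE=\mathfrak d\tilde H$.

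Let $R$ be the polynomial of Section 2.2 with weights $\xi(a)/|T|$. Its defect is zero. For a large enough constant $C$, the polynomial
$$H^\sharp=\tilde H-E+C\theta R$$
is strictly admissible. It has zero defect, and it differs from $\tilde H$ by $O(\theta)$. Apply Claim 4.2 to $H^\sharp$, and let $\theta$ decrease to the integral. ∎

#### 4.3.3. Finitely many points

**Claim 4.4.** There are a constant $L$ and a finite set $Z$ of rational interior points of $\Delta^T$ such that every $H\in\mathcal H$ satisfies
$$\gamma H(y^*)\le\max_{z\in Z}H(z)+L\max_{z\in Z}\|\mathfrak dH(z)\|_\infty+3\eta.\tag{4.6}$$

*Proof.* Let $\ell$ be the dimension of $\Delta^T$, and take a coordinate grid with a small rational mesh $h$. Consider the grid cubes that meet $\Omega$, and let $Z$ be the set of their corners. For small $h$, these cubes lie in the convex set of $\delta/2$-interior points. On that set $H$ is $O(1)$-Lipschitz by Lemma 2.1. So $\max_\Omega H\le\max_ZH+O(h)$.

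On the same set, each function $\psi(z)=\partial_{(\xi,a),d}H(z)$ is bounded by $4/\delta$ in absolute value and is nonincreasing in every coordinate. Its oscillation on a cube is therefore its value at the lowest corner minus its value at the highest corner.

Along a line of cubes in the direction $(1,\dots,1)$, these oscillations sum to at most $8/\delta$. There are $O(h^{1-\ell})$ such lines, and each cube has volume $h^\ell$. The entries of the defect are fixed linear combinations of the functions $\psi$. Hence
$$\int_\Omega\|\mathfrak dH\|_\infty\le O(1)\cdot\max_Z\|\mathfrak dH\|_\infty+O(h).$$
Choose $h$ so that the two $O(h)$ terms add at most $\eta$ to the bound of Claim 4.3. ∎

#### 4.3.4. Construction of the plan

The two maxima in (4.6) together equal the maximum of
$$\sum_z\mu_zH(z)+\sum_{z,\xi,a,d}\Lambda(z,\xi,a,d)\,(\mathfrak dH)_{\xi,a,d}(z)\tag{4.7}$$
over all distributions $\mu$ on $Z$ and all arrays $\Lambda$ with $\|\Lambda\|_1\le L$. This parameter set is compact and convex. The set $\mathcal H$ is convex, and (4.7) is bilinear and involves only finitely many linear functionals of $H$. By the minimax theorem, there is one pair $(\mu,\Lambda)$ for which (4.7) is at least $\gamma H(y^*)-3\eta$ for all $H\in\mathcal H$.

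Now let $f$, $o$ and $x$ be as in Lemma 4.1. By (4.5), we can write
$$\xi_u:=\tau(x_u)=(1-\eta)x_u+\eta\pi_u\qquad\text{with }\pi_u\in U.$$
Draw independent labels $a_u$ from the distributions $(1-\eta)o_u+\eta\pi_u$, and define
$$H(y)=\mathbb E\,F\big((y_{\xi_u,a_u})_{u\in V}\big).$$
Then $H\in\mathcal H$, and $H(z)=F(y^z)$ for $z\in Z$. By Lemma 2.1,
$$H(y^*)=F\big((1-\eta)o+\eta\pi\big)\ge f(o)-2\eta.$$

The labels $a_u$ carry the same noise $\pi_u$ that rounds $x_u$ to its type. Consequently the rounding error cancels exactly:
$$\Pr[a_u=a]-\xi_u(a)=(1-\eta)\big(o_u(a)-x_u(a)\big).$$
It follows that
$$(\mathfrak dH)_{\xi,a,d}(z)=(1-\eta)\sum_{u:\ \xi_u=\xi}\big(o_u(a)-x_u(a)\big)\,\partial_{u,d}F(y^z).$$

With $\lambda=(1-\eta)\Lambda$, the second sum in (4.7) is therefore $\sum_u\langle g_u,o_u-x_u\rangle$. The first sum is at most $\max_zF(y^z)$. This proves (4.2) with $5\eta$ in place of $6\eta$.

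It remains to make $\lambda$ rational. By Lemma 2.1, $\sum_u|\partial_{u,d}F(y^z)|$ is bounded independently of $f$ and $V$. So a close enough rational approximation of $\lambda$ costs at most another $\eta$. This proves Lemma 4.1. ∎

### 4.4. Explicit ratios

By Theorem 1.3, an approximation ratio can be proved by an inequality about equitable partitions. We give two examples. The calculations are modelled on measured continuous greedy [8].

**Theorem 4.5.** Every regular class has $\gamma>0.156$. For every finite lattice $D$, the class of nonnegative submodular functions on the powers of $D$ has $\gamma\ge1/e$.

*Proof.* Take an equitable partition for $f$, with $\max f=f(o)=1$. Let $\bar o$ be the symmetric point obtained by averaging $o$ over each block.

For the first bound, put
$$h(s,t)=F\big(s\bar o+to+(1-s-t)\boldsymbol0\big),\qquad\phi(s)=h(s,0).$$
Equitability gives $\partial_th(s,0)=\phi'(s)$. The function $h$ is nonnegative and concave in each variable. So, for $0<c<1$ and $0\le s\le1-c$,
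$$\phi(s)+c\,\phi'(s)\ \ge\ h(s,c)\ \ge\ \Big(1-\frac s{1-c}\Big)h(0,c)\ \ge\ c\Big(1-\frac s{1-c}\Big).$$
Since $\phi(0)\ge0$, integration gives $\phi(s)\ge\frac c{1-c}(1-e^{-s/c}-s)$. At $s=c\ln(1/c)\le1-c$, this bound equals $c+c^2\ln c/(1-c)$. For $c=0.43$ it exceeds $0.1562$.

For the second bound, let $X_u(s)$ be the join of a Poisson number of samples from $\bar o_u$, with mean $s$, independently for each $u$. The law of $X=X(s)$ is a symmetric point. For $\phi(s)=\mathbb E f(X)$ we have
$$\phi'(s)=\sum_u\sum_d\bar o_u(d)\;\mathbb E\big[f(X^{u\leftarrow X_u\vee d})-f(X)\big].$$
By equitability, the expectation depends only on $d$ and the block of $u$. So we may replace $\bar o_u$ by $o_u$. Diminishing returns then gives $\phi'(s)\ge\mathbb Ef(X\vee o)-\phi(s)$.

The law of $X_u\vee o_u$ is $e^{-s}o_u+(1-e^{-s})\pi_u$, where $\pi_u$ is supported on labels that are at least $o_u$. By diminishing returns, $F$ is concave on the segment from $o$ to $\pi$. Hence $\mathbb Ef(X\vee o)\ge e^{-s}$. So $\phi'\ge e^{-s}-\phi$, which gives $\phi(1)\ge1/e$. ∎

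## 5. Conclusion

For every regular class, the best ratio for unconstrained maximization is the first-order symmetry gap, and one algorithm attains it for all classes. This gives a systematic answer to the question in [15], for $k$-submodular functions and for the other classes of Section 2.1.

The theorem characterizes $\gamma$, but it does not evaluate it in closed form. We have also not bounded the size of the plan in terms of $\varepsilon$, and the hidden constants may be very large. It would be interesting to find small plans for particular classes, and to extend the theorem to all regular classes under matroid constraints.
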